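\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{mathptmx}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Pro-nilfactors and restricted differences]
{Pro-nilfactors and arithmetic progressions with restricted differences}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given $S\subset\N$, we ask whether the distribution of $S$ in nilsystems determines how the progressions $(x,T^nx,\ldots,T^{ln}x)$ with $n\in S$ behave in other systems. We prove that if $S$ is equidistributed in nilsystems, then multiple ergodic averages along $S$ have the usual limit in every ergodic distal system. For distal systems this gives multiple recurrence with random differences in the full conjectured range.

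In general the answer is negative. We construct sets $S^+$ and $S^-$, with density decaying as slowly as we please, which have the same absolutely continuous limit distribution in every minimal nilsystem, although a double correlation sequence has real part at least $3/4$ on $S^+$ and at most $-3/4$ on $S^-$. The system can be taken distal or weakly mixing. This disproves the conjectured nilsystem criterion for the mean convergence of multiple ergodic averages. It also shows that correlation sequences cannot be uniformly approximated by integrals of Riemann integrable nilsequences, which answers a question of Frantzikinakis.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}\

In this paper a \emph{topological dynamical system} (t.d.s.) is a homeomorphism $T$ of a compact metric space $X$. A \emph{measure preserving system} (m.p.s.) is an invertible measure preserving map $T$ of a standard probability space $(X,\mu)$.

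\medskip

Let $(X,T)$ be minimal and $l\in\N$. The closure $N_l(X)$ of the set
\[
\{(T^nx,T^{2n}x,\ldots,T^{ln}x):x\in X,\ n\in\Z\}
\]
is the \emph{space of arithmetic progressions of length $l$}. Glasner \cite{G94} proved that it is minimal for the group generated by $\sigma_l=T\times\cdots\times T$ and $\tau_l=T\times T^2\times\cdots\times T^l$. Its finer structure comes from the pro-nilfactors of $X$. These are topological characteristic factors up to almost one to one modifications \cite{GHSWY}, and Lian and Qiu \cite{LQ} showed that they determine the pro-nilfactors of $N_l(X)$. In an ergodic m.p.s. the pro-nilfactors control multiple ergodic averages \cite{HK05,Z07}, and every \emph{multiple correlation sequence}
\[
c(n)=\int f_0\cdot T^nf_1\cdots T^{ln}f_l\,d\mu,\qquad f_0,\ldots,f_l\in L^\infty(\mu),
\]
is a nilsequence plus a sequence tending to zero in density \cite{BHK,HK18}.

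\medskip

These theorems let the difference $n$ run through all integers. Suppose instead that $n$ is restricted to an infinite set $S\subset\N$, typically of density zero. Write $S_N=S\cap[1,N]$, let $\E_{n\in S_N}$ denote the average over $S_N$, and consider
\begin{equation}\label{avg}
\E_{n\in S_N}T^nf_1\cdots T^{ln}f_l .
\end{equation}
For $l=1$ the spectral theorem reduces the study of \eqref{avg} to rotations. A correlation sequence is an integral of exponentials, convergence in rotations implies mean convergence in all systems, and equidistribution in rotations implies recurrence. It has been expected that nilsystems play the same role when $l\geq2$.

For a minimal nilsystem $(Y,T)$ with Haar measure $m_Y$ and a point $y\in Y$, put
\[
\nu_N^{S,y}=\E_{n\in S_N}\delta_{T^ny}.
\]
We call $S$ \emph{nil-convergent} if, for all $Y$ and $y$, these measures converge to a measure $\nu^{S,y}$ that is absolutely continuous with respect to $m_Y$. We call $S$ \emph{nil-equidistributed} if moreover $\nu^{S,y}=m_Y$ always holds.

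A \emph{generalized nilsequence} is a uniform limit of sequences $F(T^ny)$, where $(Y,T)$ is a minimal nilsystem and $F$ is Riemann integrable on $Y$. An \emph{integral combination} of generalized nilsequences $\psi_\omega$ is a sequence $\int\psi_\omega(n)\,d\sigma(\omega)$. Here $\sigma$ is a complex measure, $\psi_\omega(n)$ is measurable in $\omega$, and $\sup_n|\psi_\omega(n)|$ is $|\sigma|$-integrable.

If $S$ is nil-convergent, then every generalized nilsequence has a mean along $S$. Also \eqref{avg} then converges in $L^2$ for $l=1$ in every m.p.s., and for every $l$ in every pro-nilsystem.

\begin{ques}\cite[Problems 1, 3 and 4]{F16}\label{ques}
Let $l\geq2$.

(1) Is every multiple correlation sequence a uniform limit of integral combinations of generalized nilsequences?

(2) If $S$ is nil-convergent, does \eqref{avg} converge in $L^2$ in every m.p.s.?

(3) If $S$ is nil-equidistributed, is it a set of multiple recurrence?
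\end{ques}

The problems in \cite{F16} are stated in stronger forms, with a bound on the step of the nilsystems and partly for commuting transformations. A negative answer to a question above is therefore also a negative answer to the corresponding problem. Parts (2) and (3) go back to \cite{FJLW,FLW09}. The closest earlier results are the following.

\begin{itemize}
\item Bri\"et and Green \cite{BG} answered (1) negatively when only \emph{continuous} functions $F$ are allowed. The Riemann integrable case was left open.
\item Host and Kra \cite{HK09} proved a weighted ergodic theorem which gives (2) for sets of positive density.
\item Alweiss \cite{A25} found a set that meets every Nil-Bohr$_0$ set but is not a set of multiple recurrence, even topologically; see also Green \cite{Gr26}. This concerns the intersections of a set with Nil-Bohr$_0$ sets, and not its distribution in nilsystems.
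\end{itemize}

Our main results, Theorems \ref{thm-example} and \ref{thm-negative}, answer (1) and (2) negatively. We answer (3) affirmatively for distal systems. We do not settle (3) for general systems.

\subsection{Equidistributed differences and pro-nilfactors}\

We begin with the positive result, which holds under a weaker hypothesis than equidistribution. Call $S$ \emph{nil-bounded} if there is a constant $C$, independent of $Y$ and $y$, such that every limit point of $(\nu_N^{S,y})_N$ is at most $Cm_Y$. We write $Z_k$ for the maximal $k$-step pro-nilfactor of an ergodic m.p.s.

\begin{theorem}\label{thm-distal}
Let $p_1,\ldots,p_l\in\Z[n]$ be such that all $p_i$ and all $p_i-p_j$, $i\neq j$, are non-constant. There is $k\in\N$ with the following property. Let $S$ be nil-bounded, let $(X,\mu,T)$ be ergodic and distal, and let $f_1,\ldots,f_l\in L^\infty(\mu)$. Then
\begin{equation}\label{polyavg}
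\E_{n\in S_N}T^{p_1(n)}f_1\cdots T^{p_l(n)}f_l
\end{equation}
tends to $0$ in $L^2(\mu)$ whenever $\E(f_i|Z_k)=0$ for some $i$.

If $S$ is also nil-convergent, then \eqref{polyavg} converges in $L^2(\mu)$ for all $f_1,\ldots,f_l$. If $S$ is nil-equidistributed, then the limit is the same as for $S=\N$.
\end{theorem}

\begin{cor}\label{cor-distal}
Let $S$ be nil-equidistributed and $l\in\N$.
\begin{enumerate}
\item If $(X,\mu,T)$ is ergodic and distal and $\mu(A)>0$, then
\[
\lim_{N\to\infty}\E_{n\in S_N}\mu(A\cap T^{-n}A\cap\cdots\cap T^{-ln}A)>0.
\]
\item If $(X,T)$ is a minimal distal t.d.s., then $\{(T^nx,\ldots,T^{ln}x):x\in X,\ n\in S\}$ is dense in $N_l(X)$.
\end{enumerate}
\end{cor}

For example, put each $n$ in $S$ independently with probability $s_n$, where $(s_n)$ is decreasing and $ns_n\to\infty$. It is conjectured that almost surely $S$ is good for multiple recurrence and convergence in all systems; see \cite{F16,FLW16}. Frantzikinakis \cite{F09} proved that $S$ is almost surely nil-equidistributed. So the conjecture holds for all ergodic distal systems simultaneously, and for all lengths.

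\subsection{Convergent differences and pro-nilfactors}\

In Theorem \ref{thm-distal} it is essential that one constant $C$ works for all nilsystems. We write $\T=\mathbb R/\Z$ and $e(t)=e^{2\pi it}$.

\begin{theorem}\label{thm-example}
Let $\delta:\N\to(0,1)$ tend to $0$. There are disjoint sets $S^+,S^-\subset\N$ and a subgroup $\Sigma\subset\T$ of Lebesgue measure zero with the following properties.
\begin{enumerate}
\item $|S_N^\pm|\geq\delta(N)N$ for all large $N$.
\item Both sets are nil-convergent, and $\nu^{S^+,y}=\nu^{S^-,y}$ for every minimal nilsystem $Y$ and every $y\in Y$. This measure has a density in $L^2(m_Y)$ and gives positive mass to every neighbourhood of $y$. It equals $m_Y$ unless $Y$ has an eigenvalue $e(\alpha)$ with $\alpha\in\Sigma\setminus\{0\}$.
\item There are an m.p.s. $(X,\mu,T)$ and $f_0,f_1,f_2\in L^\infty(\mu)$ such that the sequence $c(n)=\int f_0\cdot T^nf_1\cdot T^{2n}f_2\,d\mu$ satisfies
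\[
\re c(n)\geq\tfrac34\quad(n\in S^+),\qquad \re c(n)\leq-\tfrac34\quad(n\in S^-).
\]
One may take $(X,T)$ to be a minimal, uniquely ergodic, distal t.d.s. and the $f_i$ continuous of modulus one. Alternatively, one may take $(X,\mu,T)$ weakly mixing.
\item $S^+$ contains an IP-set. In the distal system of (3) there is a closed set $A$ with $\mu(A)>0$ and $A\cap T^{-n}A\cap T^{-2n}A=\emptyset$ for all $n\in S^-$.
\end{enumerate}
\end{theorem}

By \cite{FK85}, $S^+$ is a set of multiple recurrence, whereas $S^-$ is not. Yet the two sets have identical statistics in all nilsystems. The decomposition of \cite{BHK,HK18} shows that (2) and (3) cannot both hold for sets of positive lower density, so (1) is optimal.

\begin{theorem}\label{thm-negative}
Let $\delta$ be as above, and let $f_i$ and $c$ come from either system in Theorem \ref{thm-example}(3).
\begin{enumerate}
\item $\sup_{n\in\N}|c(n)-\psi(n)|\geq3/4$ for every integral combination $\psi$ of generalized nilsequences, of any steps.
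\item There is a nil-convergent set $S^*$ with $|S^*_N|\geq\delta(N)N$ for all large $N$, such that $\E_{n\in S^*_N}T^nf_1\cdot T^{2n}f_2$ does not converge, even weakly.
\end{enumerate}
\end{theorem}

Both $S^+$ and $S^-$ lie in a Bohr set $S$ with infinitely many frequencies. They are distinguished by a quadratic form in all these frequencies. The idea of reading off a quadratic form in small ``digits'' as a second difference comes from \cite{BG}; compare also \cite{A25,Gr26}. Like the sequences of Cuny and Parreau \cite{CP}, the set $S$ has uncountable spectrum. The main new step is to determine the limit distribution of $S$ in \emph{every} nilsystem. Its absolute continuity lets us handle Riemann integrable functions, and it also drives the induction on the step.

\medskip

Section 2 collects the results we quote. Section 3 proves Theorem \ref{thm-distal} and Corollary \ref{cor-distal}. Section 4, which does not depend on Section 3, constructs the example and proves Theorems \ref{thm-example} and \ref{thm-negative}.

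\section{Preliminaries}

For $t\in\T$, let $\|t\|$ be the distance from $t$ to $0$. We put $\sinc x=(\sin x)/x$ and $\sinc0=1$. In Section 4 an \emph{interval} $I$ is a finite set of consecutive integers, and its length is $|I|$.

\subsection{Joinings and distal systems}\

An \emph{$r$-fold self-joining} of $(X,\mu,T)$ is a $\sigma_r$-invariant probability measure $\lambda$ on $X^r$ whose marginals are all $\mu$. Self-joinings form a compact metrizable space for convergence on the functions $F_1\otimes\cdots\otimes F_r$ with $F_j\in L^\infty(\mu)$. For a factor $W$ of $X$, we write $\lambda^W$ for the image of $\lambda$ on $W^r$.

An extension $W'\to W$ of ergodic systems is \emph{isometric} if, up to isomorphism, $W'=W\times U/V$ with the product measure and
\[
T(w,u)=(Tw,\varphi(w)u).
\]
Here $U$ is a compact metrizable group, $V$ is a closed subgroup, and $\varphi:W\to U$ is measurable. An ergodic m.p.s. is \emph{distal} if it is obtained from the trivial system by a transfinite tower of isometric extensions and inverse limits \cite{F77,Zim}. Joining such a tower with a factor $W$ gives a tower of the same kind from $W$ to $X$. A minimal distal t.d.s. is distal in this sense for each of its ergodic measures \cite{P68}.

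\subsection{Nilsystems}\label{sec-nil}\

An \emph{$s$-step nilsystem} is a translation $Ty=by$ on $Y=G/\Gamma$, where $G$ is an $s$-step nilpotent Lie group, $\Gamma$ is a discrete cocompact subgroup and $b\in G$. The facts in this paragraph and the next can be found in \cite{HK18}. Every orbit closure in a nilsystem is a minimal nilsystem. For nilsystems, minimality, ergodicity of $m_Y$ and unique ergodicity are equivalent.

For a minimal nilsystem we assume, as we may, that $G$ is generated by $b$ and its identity component. Let $G=G_1\supset G_2\supset\cdots$ be the lower central series, and put $Y_j=G/G_{j+1}\Gamma$. Then $Y_1$ is a rotation on a compact abelian Lie group, and it is the Kronecker factor of $Y$. For $s\geq2$, the group $G_s$ acts on $Y$ through a compact abelian group. This action commutes with $T$ and has quotient $Y_{s-1}$. Hence $C(Y)$ is the closed span of functions satisfying
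\begin{equation}\label{vertical}
F(gy)=\xi(g)F(y)\qquad(g\in G_s,\ y\in Y)
\end{equation}
for some character $\xi$ of $G_s$.

\begin{theorem}\cite{ARS}\label{thm-spectrum}
In an ergodic nilsystem $Y$, the spectral measure of every function orthogonal to $L^2(Y_1)$ is absolutely continuous. In particular, such a function $F$ satisfies $T^tF\to0$ weakly in $L^2(m_Y)$ as $t\to\infty$.
\end{theorem}

\begin{theorem}\cite{L05a}\label{thm-lift}
Let $(Y,T)$ be a nilsystem, $y\in Y$ and $p_1,\ldots,p_l\in\Z[n]$. There are a minimal nilsystem $(\widetilde Y,T)$, a point $\tilde y\in\widetilde Y$ and a continuous map $\phi:\widetilde Y\to Y^l$ such that $\phi(T^n\tilde y)=(T^{p_1(n)}y,\ldots,T^{p_l(n)}y)$ for all $n\in\Z$.
\end{theorem}

\subsection{Characteristic factors}\

The factor $Z_k$ of an ergodic m.p.s. is an inverse limit of ergodic $k$-step nilsystems \cite{HK05}.

\begin{theorem}\cite{L05b}\label{thm-char}
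Let $q_1,\ldots,q_r$ be non-constant integer polynomials on $\Z^d$ with non-constant pairwise differences. There is $k$ such that the following holds in every ergodic m.p.s. For $F_1,\ldots,F_r\in L^\infty(\mu)$, the averages of $\prod_jT^{q_j(\mathbf n)}F_j$ converge in $L^2(\mu)$ along every F\o lner sequence in $\Z^d$. The limit is $0$ if $\E(F_i|Z_k)=0$ for some $i$.
\end{theorem}

\section{Equidistributed differences in distal systems}

In this section we show that a limit joining along $S$ is dominated on $Z_k$ by the usual one, and we then lift this information through the distal tower. The lifting step is a form of Furstenberg's criterion for unique ergodicity of skew products \cite{F61}. Huang, Shao and Ye \cite{HSY} used a similar lifting to prove pointwise convergence in distal systems.

\subsection{Limit joinings}\

Let $(X,\mu,T)$ be ergodic, and let $p_1,\ldots,p_l$ be as in Theorem \ref{thm-distal}. Put $r=2l$ and
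\[
q_j(n,n')=p_j(n),\qquad q_{l+j}(n,n')=p_j(n')\qquad(1\leq j\leq l).
\]
Let $\mu_{n,n'}$ be the image of $\mu$ under $x\mapsto(T^{q_j(n,n')}x)_{j\leq r}$. Define the self-joinings
\[
\lambda_N=\E_{n,n'\in S_N}\mu_{n,n'},\qquad \lambda_0=\lim_{N\to\infty}\E_{1\leq n,n'\leq N}\mu_{n,n'}.
\]
The limit exists by Theorem \ref{thm-char}. Let $k$ be given by that theorem for the $2r$ polynomials $q_j(n,n')$ and $q_j(n,n')+h$ in the variables $n,n',h$.

\begin{lemma}\label{lem-invariant}
Let $u\in L^2(\lambda_0)$ be $\sigma_r$-invariant. If $F_1,\ldots,F_r\in L^\infty(\mu)$ and $\E(F_i|Z_k)=0$ for some $i$, then
\begin{equation}\label{orth}
\int(F_1\otimes\cdots\otimes F_r)\,u\,d\lambda_0=0.
\end{equation}
Consequently $u$ is measurable with respect to $Z_k^r$. Moreover, $\lambda_0$ is relatively independent over $W^r$ for every factor $W$ that extends $Z_k$.
\end{lemma}

\begin{proof}
Put $F=F_1\otimes\cdots\otimes F_r$. By the mean ergodic theorem, the squared norm of the projection of $F$ onto the $\sigma_r$-invariant functions is
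\[
\lim_{H\to\infty}\E_{1\leq h\leq H}\lim_{N\to\infty}\E_{1\leq n,n'\leq N}\int\prod_{j=1}^rT^{q_j(n,n')+h}F_j\cdot T^{q_j(n,n')}\overline{F_j}\,d\mu .
\]
This is a limit of averages over boxes $[1,N_H]^2\times[1,H]$, provided $N_H$ grows fast enough. These boxes form a F\o lner sequence, so the limit is $0$. This proves \eqref{orth}.

Taking $u=1$ gives the relative independence, since $\E(F_i|W)=0$ implies $\E(F_i|Z_k)=0$. Next, $u'=u-\E(u|Z_k^r)$ is invariant. By \eqref{orth} and multilinearity, the integral of $u'$ against any product function is unchanged when each $F_j$ is replaced by $\E(F_j|Z_k)$. So this integral vanishes, and $u'=0$.
\end{proof}

\begin{lemma}\label{lem-dominated}
If $S$ is nil-bounded with constant $C$, then every limit point $\lambda$ of $(\lambda_N)$ satisfies $\lambda^{Z_k}\leq C^2\lambda_0^{Z_k}$.
\end{lemma}

\begin{proof}
As $Z_k$ is an inverse limit, it suffices to prove $\lambda^Y\leq C^2\lambda_0^Y$ for each nilsystem factor $Y$ of $Z_k$. For $y\in Y$ take $\widetilde Y,\tilde y,\phi$ from Theorem \ref{thm-lift}, and put
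\[
\eta_{y,N}=\phi_*\nu_N^{S,\tilde y},\qquad \eta_y=\phi_*m_{\widetilde Y}.
\]
Then $\lambda_N^Y=\int\eta_{y,N}\times\eta_{y,N}\,dm_Y(y)$. By unique ergodicity of $\widetilde Y$ and dominated convergence, $\lambda_0^Y=\int\eta_y\times\eta_y\,dm_Y(y)$.

Every limit point of $(\eta_{y,N})_N$ is at most $C\eta_y$. So for continuous $\Phi\geq0$ on $Y^r$,
\[
\limsup_{N\to\infty}\int\Phi\,d(\eta_{y,N}\times\eta_{y,N})\leq C^2\int\Phi\,d(\eta_y\times\eta_y).
\]
Integrating in $y$ and applying Fatou's lemma completes the proof.
\end{proof}

\subsection{Lifting through isometric extensions}\

\begin{prop}\label{prop-lifting}
Suppose that $X$ is distal. Let $\lambda$ be an $r$-fold self-joining with $\lambda^{Z_k}=g\lambda_0^{Z_k}$ for some bounded function $g$ on $Z_k^r$. Then $\lambda=g\lambda_0$.
\end{prop}

\begin{proof}
We prove $\lambda^W=g\lambda_0^W$ by transfinite induction along a tower from $Z_k$ to $X$. The identity passes to inverse limits. Assume that it holds for $W$, and let $W'=W\times U/V$ be the next factor, with cocycle $\varphi$. Let $m$ be the $U^r$-invariant probability measure on $(U/V)^r$. By Lemma \ref{lem-invariant}, $\lambda_0^{W'}=\lambda_0^W\times m$.

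Disintegrate $\lambda^{W'}=\int\delta_w\times\lambda_w\,d\lambda^W(w)$. Invariance means that, almost everywhere, $\lambda_{\sigma_rw}$ is the translate of $\lambda_w$ by $(\varphi(w_1),\ldots,\varphi(w_r))\in U^r$. Let $\zeta$ be a continuous, conjugation invariant probability density on $U^r$. Convolution with $\zeta$ commutes with translations, so
\[
\lambda_\zeta=\int\delta_w\times(\zeta*\lambda_w)\,d\lambda^W(w)
\]
is $\sigma_r$-invariant. Since $\zeta*\lambda_w\leq\|\zeta\|_\infty m$, the measure $\lambda_\zeta$ has a bounded density with respect to $\lambda_0^{W'}$. This density is invariant, so by Lemma \ref{lem-invariant} it is a function of $w$ alone. Therefore $\zeta*\lambda_w=m$ for $\lambda^W$-almost every $w$.

Let $\zeta$ run through a sequence of such densities converging to the point mass at the identity. We obtain $\lambda_w=m$ almost everywhere, that is, $\lambda^{W'}=g\lambda_0^{W'}$.
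\end{proof}

\subsection{Proofs of Theorem \ref{thm-distal} and Corollary \ref{cor-distal}}\

\begin{proof}[Proof of Theorem \ref{thm-distal}]
The squared $L^2$ norm of \eqref{polyavg} equals
\[
\int f_1\otimes\cdots\otimes f_l\otimes\overline{f_1}\otimes\cdots\otimes\overline{f_l}\,d\lambda_N .
\]
By Lemma \ref{lem-dominated} and Proposition \ref{prop-lifting}, every limit point of $(\lambda_N)$ has the form $g\lambda_0$ with $g$ bounded and invariant. If $\E(f_i|Z_k)=0$, then \eqref{orth} shows that the integral tends to $0$.

For the other assertions we may now replace each $f_j$ by $\E(f_j|Z_k)$. We then approximate these functions in $L^2$ by continuous functions on a nilsystem factor, without increasing their sup norms. The resulting error in \eqref{polyavg} is small uniformly in $N$, and the same holds for $S=\N$. For continuous functions on a nilsystem, Theorem \ref{thm-lift} shows that \eqref{polyavg} converges at every point when $S$ is nil-convergent. When $S$ is nil-equidistributed, the limit is the same as for $\N$.
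\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-distal}]
Part (1) follows from Theorem \ref{thm-distal} and Furstenberg's multiple recurrence theorem \cite{F77}.

For (2), choose an ergodic measure $\mu$ on $X$, and let $\mu_\Delta$ be its diagonal image on $X^l$. By Theorem \ref{thm-distal}, the averages of $(\tau_l^n)_*\mu_\Delta$ over $S_N$ and over $[1,N]$ have a common limit $\lambda$. This measure is carried by $N_l(X)$ and is invariant under $\sigma_l$ and $\tau_l$. By Glasner's theorem its support is all of $N_l(X)$. Its support also lies in the closure of the set in (2).
\end{proof}

\section{Convergent differences in nilsystems}

In this section the constants in $O(\cdot)$ are absolute. We first construct a Bohr set $S$ and a function $Q$ on it. We then find the joint distribution of $Q(n)$ and $T^ny$ along $S$, first in rotations and then in all nilsystems.

\subsection{The example}\

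Fix $\delta$ as in Theorem \ref{thm-example}, and put
\[
\epsilon_j=2^{-j-7},\qquad K_j=\epsilon_j^{-4},\qquad \gamma_k=\prod_{j<k}2\epsilon_j .
\]
We choose $\theta_1,\theta_2,\ldots\in(0,1)$ inductively. Suppose that $\theta_1,\ldots,\theta_{k-1}$ have been chosen and that $1,\theta_1,\ldots,\theta_{k-1}$ are rationally independent. Put
\[
B_k=\{n\in\Z:\|n\theta_j\|\leq\epsilon_j\text{ for all }j<k\},\qquad Q_k(n)=\sum_{j<k}K_j\|n\theta_j\|^2 .
\]
For $m\in\Z^{k-1}$ and $r\in\Z$, put $m\cdot\theta=\sum_{j<k}m_j\theta_j$ and
\[
a_{k,r}(m)=\prod_{j<k}\frac1{2\epsilon_j}\int_{-\epsilon_j}^{\epsilon_j}e(rK_jz^2+m_jz)\,dz .
\]
Let $M_k^0$ be the set of $m\in\Z^{k-1}$ with $|m_j|\leq k/\epsilon_j$ for all $j<k$.

\begin{lemma}\label{lem-local}
There are a finite set $M_k\subset\Z^{k-1}$ containing $M_k^0$ and a number $L_k^0$ with the following property. Let $|r|\leq k$, let $\alpha\in\T$, and let $m\in M_k$ minimize $\|\alpha-m\cdot\theta\|$. Then for every interval $I$ with $|I|\geq L_k^0$,
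\[
\Big|\frac1{\gamma_k|I|}\sum_{n\in I\cap B_k}e(rQ_k(n)+n\alpha)-a_{k,r}(m)\,\E_{n\in I}e\big(n(\alpha-m\cdot\theta)\big)\Big|\leq2^{-k}.
\]
\end{lemma}

\begin{proof}
On $\T^{k-1}$ define
\[
W_r(z)=\gamma_k^{-1}\prod_{j<k}1_{\|z_j\|\leq\epsilon_j}\,e(rK_j\|z_j\|^2).
\]
Then $\int W_r(z)e(m\cdot z)\,dz=a_{k,r}(m)$. Choose $M_k\supset M_k^0$ and trigonometric polynomials $P_r(z)=\sum_{m\in M_k}b_r(m)e(-m\cdot z)$ with $\|W_r-P_r\|_1<2^{-k-2}$ for $|r|\leq k$. In particular $|b_r(m)-a_{k,r}(m)|<2^{-k-2}$.

The function $|W_r-P_r|$ is Riemann integrable. By Weyl's theorem, its average over the points $(n\theta_j)_{j<k}$, $n\in I$, is less than $2^{-k-2}$ for all long enough $I$. So we may replace $W_r$ by $P_r$ at that cost.

The points $m'\cdot\theta$ with $m'\in M_k$ are distinct in $\T$. Hence all of them except $m\cdot\theta$ stay at a distance from $\alpha$ that is bounded below independently of $\alpha$. For long $I$ their total contribution is less than $2^{-k-2}$.
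\end{proof}

By Dirichlet's theorem there is $h_k\in\N$ with $\sum_{j<k}K_j\|h_k\theta_j\|\leq4^{-k}$. Choose an integer $L_k\geq\max(L_k^0,h_k)$. When $k\geq2$, require also $L_k\geq\max(L_{k-1},1/\theta_{k-1})$. Finally choose $\theta_k>0$, rationally independent of $1,\theta_1,\ldots,\theta_{k-1}$, so small that the number $R_k=\epsilon_k/\theta_k$ satisfies the following:
\begin{enumerate}
\item[(a)] $K_k\theta_kL_k\leq4^{-k}$;
\item[(b)] $\|m\cdot\theta\|>k/R_k$ for every non-zero $m\in M_k^0$;
\item[(c)] $\delta(N)\leq\gamma_k\epsilon_k/100$ for all $N\geq R_k$.
\end{enumerate}
This completes the induction. From (a) and the choice of $L_k$ we get
\begin{equation}\label{scales}
R_k\geq100\cdot4^kL_k,\qquad R_{k+1}\geq100/\theta_k\geq100R_k,\qquad L_k\sum_{j\geq k}K_j\theta_j\leq2\cdot4^{-k}.
\end{equation}

Now define
\[
S=\{n\in\N:\|n\theta_j\|\leq\epsilon_j\text{ for all }j\},\qquad Q(n)=\sum_{j\geq1}K_j\|n\theta_j\|^2,
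\]
and
\[
S^+=\{n\in S:\|Q(n)\|\leq\tfrac1{20}\},\qquad S^-=\{n\in S:\|Q(n)-\tfrac12\|\leq\tfrac1{20}\}.
\]
The function $d(h)=\sum_jK_j\|h\theta_j\|$ is finite and subadditive. Since $\|\cdot\|^2$ is $1$-Lipschitz on $\T$, we have
\begin{equation}\label{rigid}
|Q(n+h)-Q(n)|\leq d(h),\qquad d(h_k)\leq3\cdot4^{-k},
\end{equation}
where the second bound uses \eqref{scales}. As $d(h)>0$ for $h\neq0$, it follows that $h_k\to\infty$. Every finite sum $h$ of terms $h_k$ with distinct indices $k\geq4$ has $d(h)\leq1/64$, and so lies in $S^+$. Thus $S^+$ contains an IP-set.

\medskip

The next two lemmas reduce averages over $S_N$ to those in Lemma \ref{lem-local}. Put
\[
C_k(N)=\{1\leq n\leq N:\|n\theta_j\|\leq\epsilon_j\text{ for all }j\geq k\},
\]
so that $S_N=B_k\cap C_k(N)$. The \emph{components} of $C_k(N)$ are its maximal subintervals.

\begin{lemma}\label{lem-components}
If $N\geq R_k$, then $C_k(N)$ has at most $3|C_k(N)|/R_k$ components. If $R_k\leq N<R_{k+1}$, then $|C_k(N)|\geq\epsilon_kN/4$.
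\end{lemma}

\begin{proof}
The integers $n$ with $\|n\theta_j\|\leq\epsilon_j$ form \emph{$j$-blocks}. These are the sets of integers within distance $R_j$ of the multiples of $1/\theta_j$, and each has at least $R_j$ elements. An interval $J$ meets at most $\theta_j|J|+2$ of the $j$-blocks and contains at least $\theta_j|J|-2$ of them. Write $c_j=|C_j(N)|$, and let $b_j$ be the number of components of $C_j(N)$.

Let $t\geq k$ satisfy $R_t\leq N<R_{t+1}$. The conditions with $j>t$ hold on all of $[1,N]$. So the first component of $C_t(N)$ is $[1,\lfloor R_t\rfloor]$, and every component other than the last has at least $\lfloor R_t\rfloor$ elements. Hence
\[
c_t\geq\max(1,b_t-1)\lfloor R_t\rfloor\geq b_tR_t/3 .
\]
We also have $c_t\geq\max(\lfloor R_t\rfloor,R_t(\theta_tN-2))$. This is at least $\epsilon_tN/4$, as one sees by treating $\theta_tN\leq3$ and $\theta_tN>3$ separately.

Now suppose that $b_{j+1}\leq3c_{j+1}/R_{j+1}$. By \eqref{scales}, $b_{j+1}\leq0.03\,\theta_jc_{j+1}$. Counting $j$-blocks in each component of $C_{j+1}(N)$ gives
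\[
b_j\leq\theta_jc_{j+1}+2b_{j+1}\leq1.06\,\theta_jc_{j+1},\qquad c_j\geq R_j(\theta_jc_{j+1}-2b_{j+1})\geq0.94\,R_j\theta_jc_{j+1}.
\]
So $b_j\leq3c_j/R_j$, and the lemma follows by decreasing induction on $j$.
\end{proof}

\begin{lemma}\label{lem-tiling}
Let $N\geq R_k$, and let $L$ be an integer with $L_k\leq L\leq R_k/10$. There is a non-empty family $\mathcal I$ of disjoint intervals of length $L$ in $C_k(N)$ such that, for every $u:\Z\to\mathbb C$ with $|u|\leq1$,
\[
\E_{n\in S_N}u(n)=\E_{I\in\mathcal I}\frac1{\gamma_kL}\sum_{n\in I\cap B_k}u(n)+O(2^{-k}+L/R_k).
\]
Moreover $|S_N|\geq\gamma_k|C_k(N)|/4$ and $|S_N|=\gamma_k|C_k(N)|\,(1+O(2^{-k}+L/R_k))$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-local} with $r=0$ and $\alpha=0$, every interval $I$ of length $L$ satisfies
\begin{equation}\label{count}
\big||I\cap B_k|-\gamma_kL\big|\leq2^{-k}\gamma_kL .
\end{equation}
Cut each component of $C_k(N)$ into intervals of length $L$ and one shorter remainder. Let $\mathcal I$ consist of the intervals of length $L$. By Lemma \ref{lem-components},
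\[
|C_k(N)|\geq|\mathcal I|L\geq(1-3L/R_k)|C_k(N)|\geq|C_k(N)|/2 .
\]
By \eqref{count}, each remainder contains at most $2\gamma_kL$ points of $B_k$. So the remainders contain $O(\gamma_k|C_k(N)|L/R_k)$ points of $S_N$ in total. The estimates for $|S_N|$ now follow by summing \eqref{count} over $\mathcal I$. The formula for the average follows on dividing by $|S_N|$.
\end{proof}

\subsection{Distribution in rotations}\

For $m\in\Z^\N$ write $m_{<k}=(m_1,\ldots,m_{k-1})$. By \eqref{scales},
\begin{equation}\label{tail}
\sum_{j\geq k}|m_j|\theta_j\leq\frac2{R_k}\sup_{j\geq k}|m_j|\epsilon_j .
\end{equation}
Consider the group $\mathcal M=\{m\in\Z^\N:\sum_jm_j^2\epsilon_j^2<\infty\}$ and the homomorphism
\[
\Theta:\mathcal M\to\T,\qquad\Theta(m)=\sum_jm_j\theta_j .
\]
It is injective. Indeed, if $\Theta(m)=0$, then for all large $k$ we have $m_{<k}\in M_k^0$, and $\|m_{<k}\cdot\theta\|\leq k/R_k$ by \eqref{tail}. Then (b) gives $m_{<k}=0$.

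Put $\Sigma=\Theta(\mathcal M)$. The sets $\{m:\sum_jm_j^2\epsilon_j^2\leq C\}$ are compact in the product topology, and $\Theta$ is continuous on them, so $\Sigma$ is $\sigma$-compact. It is torsion free, hence a proper subgroup of $\T$. By Steinhaus's theorem it has measure zero.

\begin{prop}\label{prop-rotation}
For all $r\in\Z$ and $\alpha\in\T$,
\[
\lim_{N\to\infty}\E_{n\in S_N}e(rQ(n)+n\alpha)=
\begin{cases}
\prod_j\sinc(2\pi m_j\epsilon_j)&\text{if }r=0\text{ and }\alpha=\Theta(m),\ m\in\mathcal M,\\
0&\text{otherwise.}
\end{cases}
\]
\end{prop}

\begin{proof}
We divide the proof into three claims.

\medskip

\noindent{\bf Claim 1:} If $r\neq0$, then the limit is $0$.

\begin{proof}[Proof of Claim 1]
By van der Corput's second derivative estimate, the $j$th factor of $a_{k,r}(m)$ is $O(\epsilon_j^{-1}K_j^{-1/2})=O(\epsilon_j)$. All factors have modulus at most $1$. So $a_{k,r}(m)=O(\epsilon_{k-1})$ uniformly in $m$.

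Let $k\geq|r|+1$, and apply Lemma \ref{lem-tiling} with $L=L_k$. By \eqref{scales}, $Q-Q_k$ varies by at most $2\cdot4^{-k}$ on each $I\in\mathcal I$. Lemma \ref{lem-local} now gives
\[
\E_{n\in S_N}e(rQ(n)+n\alpha)=O(\epsilon_{k-1}+2^{-k}+|r|4^{-k})\qquad(N\geq R_k).
\]
Let $k\to\infty$.
\end{proof}

\noindent{\bf Claim 2:} The formula holds for $r=0$ and $\alpha=\Theta(m)$.

\begin{proof}[Proof of Claim 2]
Choose $k=k(N)$ with $R_k\leq N<R_{k+1}$, and put $\alpha_k=m_{<k}\cdot\theta$. For $n\in S_N$, \eqref{tail} gives
\[
\|n\alpha-n\alpha_k\|\leq|m_k|\,\|n\theta_k\|+R_{k+1}\sum_{j>k}|m_j|\theta_j\leq3\sup_{j\geq k}|m_j|\epsilon_j .
\]
The right side tends to $0$ as $N\to\infty$. For large $k$ we have $m_{<k}\in M_k$. Lemmas \ref{lem-tiling} and \ref{lem-local}, with $L=L_k$, then give
\[
\E_{n\in S_N}e(n\alpha_k)=\prod_{j<k}\sinc(2\pi m_j\epsilon_j)+O(2^{-k}).
\]
These products converge, because $m\in\mathcal M$ and $1-\sinc x=O(x^2)$.
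\end{proof}

\noindent{\bf Claim 3:} If $\limsup_N|\E_{n\in S_N}e(n\alpha)|>0$, then $\alpha\in\Sigma$.

\begin{proof}[Proof of Claim 3]
Suppose that the upper limit exceeds $4\kappa>0$, and fix $0<\eta\leq1/10$ sufficiently small in terms of $\kappa$. For each large $k$, choose $N\geq R_k$ at which the average has modulus greater than $4\kappa$. Apply Lemma \ref{lem-tiling} with $L=\lfloor\eta R_k\rfloor$, and then Lemma \ref{lem-local}. We obtain an interval $I$ of length $L$ and $m^{(k)}\in\Z^{k-1}$ such that
\begin{equation}\label{resonance}
\prod_{j<k}\big|\sinc(2\pi m_j^{(k)}\epsilon_j)\big|\geq\kappa,\qquad\big|\E_{n\in I}e\big(n(\alpha-m^{(k)}\cdot\theta)\big)\big|\geq\kappa .
\end{equation}
Hence there is $C$, independent of $k$, such that
\[
|m_j^{(k)}|\leq C/\epsilon_j\quad(j<k),\qquad\|\alpha-m^{(k)}\cdot\theta\|\leq C/R_k .
\]

Put $m'=m^{(k+1)}_{<k}-m^{(k)}$. Then $|m'_j|\leq2C/\epsilon_j$ and
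\[
\|m'\cdot\theta\|\leq C/R_{k+1}+|m_k^{(k+1)}|\theta_k+C/R_k\leq3C/R_k .
\]
By (b), $m'=0$ once $k\geq3C$. So there is $m\in\Z^\N$ with $m_{<k}=m^{(k)}$ for all large $k$. The first inequality in \eqref{resonance} forces $\sum_j\min(1,m_j^2\epsilon_j^2)<\infty$. Thus $m\in\mathcal M$ and $\alpha=\lim_km^{(k)}\cdot\theta=\Theta(m)$.
\end{proof}

The three claims cover all cases.
\end{proof}

\begin{lemma}\label{lem-shift}
For every $k$,
\[
\limsup_{N\to\infty}\frac{|\{n\in S_N:n+h_k\notin S_N\}|}{|S_N|}=O(4^{-k}).
\]
\end{lemma}

\begin{proof}
Let $n\in S_N$ and $n+h_k\notin S_N$. Then $n+h_k\notin C_k(N)$ or $n+h_k\notin B_k$.

In the first case $n$ is among the last $L_k$ elements of a component of $C_k(N)$. By \eqref{count} and Lemmas \ref{lem-components} and \ref{lem-tiling}, such $n$ make up a proportion $O(L_k/R_k)=O(4^{-k})$ of $S_N$.

For the second case, apply Proposition \ref{prop-rotation} to the multiples of $\theta_j$. It shows that $n\theta_j$, $n\in S$, is uniformly distributed in the arc $[-\epsilon_j,\epsilon_j]$. So the upper frequency of this case is at most $\sum_{j<k}\|h_k\theta_j\|/\epsilon_j\leq4^{-k}$.
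\end{proof}

\subsection{Distribution in nilsystems}\

\begin{prop}\label{prop-nil}
Let $(Y,T)$ be a minimal nilsystem and $y\in Y$. There is a probability density $\rho\in L^2(Y_1)\subset L^2(m_Y)$ such that, for all $F\in C(Y)$ and $r\in\Z$,
\begin{equation}\label{limit}
\lim_{N\to\infty}\E_{n\in S_N}e(rQ(n))F(T^ny)=
\begin{cases}
\int F\rho\,dm_Y&\text{if }r=0,\\
0&\text{if }r\neq0.
\end{cases}
\end{equation}
The measure $\nu=\rho\,m_Y$ gives positive mass to every neighbourhood of $y$. Moreover $\rho=1$ unless $Y$ has an eigenvalue $e(\alpha)$ with $\alpha\in\Sigma\setminus\{0\}$.
\end{prop}

\begin{proof}
We argue by induction on the step $s$.

\medskip

\noindent{\bf Step 1: Rotations.}

Let $s=1$. Then $Y$ is a compact abelian Lie group, and we take $y$ as its origin. Sending each character to its eigenvalue identifies the dual of $Y$ with a finitely generated subgroup $\Lambda\subset\T$. By Proposition \ref{prop-rotation} the limits in \eqref{limit} exist, and they vanish for $r\neq0$. For $r=0$ they define a probability measure $\nu$ whose Fourier coefficients vanish outside $\Lambda_0=\Lambda\cap\Sigma$. In particular $\nu=m_Y$ if $\Lambda_0=\{0\}$.

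The group $\Theta^{-1}(\Lambda_0)$ is a finitely generated subgroup of $\Z^\N$. So for some $J$ the projection to the first $J$ coordinates is injective on it. Therefore
\[
\sum_{\alpha\in\Lambda}|\hat\nu(\alpha)|^2\leq\prod_{j\leq J}\sum_{m\in\Z}\sinc^2(2\pi m\epsilon_j)<\infty ,
\]
and $\nu$ has a density $\rho\in L^2(m_Y)$.

To prove positivity, choose a basis $\Theta(m^1),\ldots,\Theta(m^t)$ of $\Lambda_0$. The corresponding characters define a surjective homomorphism $\phi:Y\to\T^t$, and $\nu$ is invariant under $\ker\phi$. Put $v_j=(m_j^1,\ldots,m_j^t)$, and let $U_j$ be independent random variables, uniform on $[-\epsilon_j,\epsilon_j]$. The series $\sum_jU_jv_j$ converges in $L^2$. Comparing Fourier coefficients shows that its law modulo $\Z^t$ is $\phi_*\nu$.

A long tail of this series is small with probability at least $1/2$. Independently, the finitely many remaining terms are all small with positive probability. So $\phi_*\nu$ charges every neighbourhood of $0$. The map $\phi$ is open, and the conditional measures of $\nu$ on its fibres have full support. Hence $\nu$ charges every neighbourhood of $y$.

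\medskip

\noindent{\bf Step 2: The inductive step.}

Let $s\geq2$, and let $\rho$ be the density given by the induction hypothesis for $Y_{s-1}$. Then \eqref{limit} holds for all $G_s$-invariant $F\in C(Y)$. It remains to treat continuous $F$ with $|F|\leq1$ that satisfy \eqref{vertical} for a non-trivial character $\xi$. Such an $F$ is orthogonal to $L^2(Y_{s-1})$. So $\int F\rho\,dm_Y=0$, and we must show that the limit is $0$ for every $r$.

Fix $p\in\N$. By Theorem \ref{thm-spectrum}, $T^{h_k}F\to0$ weakly as $k\to\infty$. Since $\rho\in L^2$, we can choose $t_1,\ldots,t_p$ one after another from $\{h_k:k\geq p\}$ so that
\[
\Big|\int T^{t_i}F\cdot\overline{T^{t_j}F}\cdot\rho\,dm_Y\Big|\leq\frac1p\qquad(j<i).
\]
Put $F_p=\frac1p\sum_{i\leq p}T^{t_i}F$. Then $\int|F_p|^2\rho\,dm_Y\leq2/p$. The function $F_p$ also satisfies \eqref{vertical}, so $|F_p|^2$ is $G_s$-invariant. By the induction hypothesis,
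\[
\lim_{N\to\infty}\E_{n\in S_N}|F_p(T^ny)|^2\leq2/p .
\]

On the other hand, Lemma \ref{lem-shift} and \eqref{rigid} allow us to shift $n$ by each $t_i$. Averaging over $i$ gives
\[
\limsup_{N\to\infty}\Big|\E_{n\in S_N}e(rQ(n))\big(F(T^ny)-F_p(T^ny)\big)\Big|=O\big((1+|r|)4^{-p}\big).
\]
By the Cauchy--Schwarz inequality,
\[
\limsup_{N\to\infty}\big|\E_{n\in S_N}e(rQ(n))F(T^ny)\big|\leq\sqrt{2/p}+O\big((1+|r|)4^{-p}\big).
\]
Letting $p\to\infty$ proves \eqref{limit}.

The last two assertions pass from $Y_1$ to $Y$. Indeed, the two systems have the same eigenvalues, the map $Y\to Y_1$ is open, and the conditional measures of $m_Y$ on its fibres have full support.
\end{proof}

\subsection{Proof of Theorem \ref{thm-example}}\

\begin{proof}
By Proposition \ref{prop-nil}, the points $(Q(n)\bmod1,\,T^ny)$ with $n\in S$ are equidistributed in $\T\times Y$ for the product of Lebesgue measure and $\nu$. Therefore
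\begin{equation}\label{tenth}
|S_N^\pm|/|S_N|\to1/10,
\end{equation}
and $\nu_N^{S^\pm,y}\to\nu$. This proves (2).

For $R_k\leq N<R_{k+1}$, Lemmas \ref{lem-components} and \ref{lem-tiling} give
\begin{equation}\label{density}
|S_N|\geq(1-O(2^{-k}))\gamma_k\epsilon_kN/4 .
\end{equation}
Together with \eqref{tenth} and (c), this proves (1). We have already seen that $S^+$ contains an IP-set. It remains to construct the two systems.

\medskip

\noindent{\bf Step 1: The distal system.}

Put $\theta=(\theta_j)_j\in\T^\N$ and
\[
\varphi(z)=\frac12\sum_{j\geq1}K_j\big(\|z_j+\theta_j\|^2-\|z_j\|^2\big),\qquad z\in\T^\N .
\]
The series converges uniformly, since $\sum_jK_j\theta_j<\infty$. On $X=\T^\N\times\T$, with Haar measure $\mu$, define
\[
T(z,w)=(z+\theta,\ w+\beta+\varphi(z)).
\]
This is a circle extension of a minimal rotation, so it is distal.

If $\mu$ is not ergodic, then $e(r(\beta+\varphi))$ is a measurable coboundary for some $r\neq0$. If this holds for $\beta$ and $\beta'$ with the same $r$, then $e(r(\beta-\beta'))$ is an eigenvalue of the rotation. So $\mu$ is ergodic for all but countably many $\beta$, and we fix such a $\beta$. By \cite{F61}, $(X,T)$ is then uniquely ergodic. It is minimal because $\mu$ has full support.

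Let
\[
P=\{z\in\T^\N:\|z_j\|\leq\tfrac12-2\epsilon_j\text{ for all }j\}.
\]
This set is closed and has measure at least $1-4\sum_j\epsilon_j=31/32$. Let $z\in P$ and $n\in S$. Represent $z_j$ in $[-\frac12,\frac12]$, and represent $n\theta_j$ by $t_j\in[-\epsilon_j,\epsilon_j]$. Then $z_j$, $z_j+t_j$ and $z_j+2t_j$ all lie in $[-\frac12,\frac12]$. If $w_i$ denotes the last coordinate of $T^{in}(z,w)$, it follows that
\begin{equation}\label{second}
w_0-2w_1+w_2=\frac12\sum_jK_j\big(z_j^2-2(z_j+t_j)^2+(z_j+2t_j)^2\big)=Q(n)\pmod1 .
\end{equation}

Take $f_0=f_2=e(w)$ and $f_1=e(-2w)$. By \eqref{second}, $|c(n)-e(Q(n))|\leq1/16$ for all $n\in S$. Since $\cos(\pi/10)>0.95$, the inequalities in (3) follow.

Take $A=P\times\{w:\|w\|\leq1/10\}$. If $n\in S$ and $A\cap T^{-n}A\cap T^{-2n}A\neq\emptyset$, then \eqref{second} gives $\|Q(n)\|\leq2/5$. On $S^-$ we have $\|Q(n)\|\geq9/20$. This proves (4).

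\medskip

\noindent{\bf Step 2: The weakly mixing system.}

For $J\geq0$ put
\[
\Omega_J=\{z\in\T^\N:\|z_j\|\leq\tfrac14\text{ for all }j>J\},\qquad\Omega=\bigcup_J\Omega_J .
\]
Give $\Omega_J$ the product of the measures $2\,dz_j$, taken on $\T$ for $j\leq J$ and on $[-\frac14,\frac14]$ for $j>J$. These measures are consistent, and they define a $\sigma$-finite measure $\tilde m$ on $\Omega$.

For a compact set $D\subset\Omega_J$, the mass $\tilde m(D)$ is the limit, as $i\to\infty$, of $2^i$ times the Haar measure of the projection of $D$ to $\T^i$. So $\tilde m(D+\theta)=\tilde m(D)$ whenever $D$ is compact and both $D$ and $D+\theta$ lie in some $\Omega_J$. Since $\sum_j\theta_j<\infty$, the Borel--Cantelli lemma gives $z\pm\theta\in\Omega$ for $\tilde m$-almost every $z$. By inner regularity, $\tilde m$ is invariant under translation by $\theta$.

Hence $\tilde\mu=\tilde m\times dw$ is a $\sigma$-finite $T$-invariant measure on $X$, carried by the $\mu$-null set $\Omega\times\T$. By unique ergodicity, no invariant set has finite positive $\tilde\mu$-measure. The Poisson suspension of $(X,\tilde\mu,T)$ is therefore a weakly mixing m.p.s.; see \cite{Roy}. We denote its transformation by $T_*$ and its measure by $\mu_*$.

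Put $g_0=g_2=1_{\Omega_0}(z)e(w)$ and $g_1=1_{\Omega_0}(z)e(-2w)$. Let $F_i$ be the sum of $g_i$ over the points of the Poisson configuration. Each $g_i$ is bounded, has integral zero, and vanishes outside a set of finite measure. So $F_i\in L^3(\mu_*)$, and the third moment formula for Poisson sums applies. Since $\Omega_0\subset P$, it combines with \eqref{second} to give, for $n\in S$,
\[
\int F_0\cdot T_*^nF_1\cdot T_*^{2n}F_2\,d\mu_*=\int g_0\cdot T^ng_1\cdot T^{2n}g_2\,d\tilde\mu=e(Q(n))\prod_j(1-4\|n\theta_j\|).
\]
The last product is at least $31/32$. Finally, choose bounded functions $f_i$ close to $F_i$ in $L^3(\mu_*)$. By H\"older's inequality we can make the change in the correlation smaller than $1/20$ for all $n$. The inequalities in (3) follow again.
\end{proof}

\subsection{Proof of Theorem \ref{thm-negative}}\

\begin{proof}
(1) For a bounded sequence $\psi$ put
\[
D_N(\psi)=\E_{n\in S_N^+}\psi(n)-\E_{n\in S_N^-}\psi(n).
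\]
Let $\psi(n)=F(T^ny)$ with $F$ Riemann integrable on a minimal nilsystem $Y$. Since $\nu\ll m_Y$, the discontinuities of $F$ form a $\nu$-null set. So both averages tend to $\int F\,d\nu$, and $D_N(\psi)\to0$. This property is preserved under uniform limits. By dominated convergence it is also preserved under integral combinations. As $\re D_N(c)\geq3/2$ for all large $N$, we conclude that $2\sup_n|c(n)-\psi(n)|\geq3/2$.

\medskip

(2) Put $A_0=0$, and choose integers $A_1<A_2<\cdots$ with $S_{A_1}\neq\emptyset$ and $|S_{A_{i+1}}|\geq2^i|S_{A_i}|$. Let $S^*$ agree with $S^+$ on $(A_i,A_{i+1}]$ for even $i$, and with $S^-$ on $(A_i,A_{i+1}]$ for odd $i$.

Fix a minimal nilsystem $Y$, a point $y\in Y$ and $F\in C(Y)$. By \eqref{tenth} and Theorem \ref{thm-example}(2),
\[
\sum_{n\in S_N^\pm}F(T^ny)=\frac{|S_N|}{10}\int F\,d\nu+o(|S_N|).
\]
Apply this at $N$ and at each $A_i\leq N$, and add the contributions of the successive intervals. The main terms telescope. The errors add up to $o(|S_N|)$, because $|S_{A_i}|$ grows at least geometrically. So the same formula holds for $S^*_N$. It follows that $S^*$ is nil-convergent and that $|S_N^*|/|S_N|\to1/10$. By \eqref{density} and (c), $|S^*_N|\geq\delta(N)N$ for all large $N$.

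For $N=A_{i+1}$, all but a proportion $o(1)$ of $S_N^*$ lies in $(A_i,A_{i+1}]$. Hence
\[
\limsup_{N\to\infty}\re\E_{n\in S_N^*}c(n)\geq\frac34,\qquad\liminf_{N\to\infty}\re\E_{n\in S_N^*}c(n)\leq-\frac34 .
\]
Since $\E_{n\in S_N^*}c(n)$ is the integral of $f_0$ against $\E_{n\in S_N^*}T^nf_1\cdot T^{2n}f_2$, these averages do not converge weakly.
\end{proof}

\end{document}
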